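\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\alph*)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Weights on Hecke Algebras}
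\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hecke Algebra, Complex Reflection Group, Grading, Purity,
Defect, Jantzen Filtration.}
\subjclass[2020]{20C08, 20F55, 14F20}

\begin{abstract}
We prove that the Hecke algebra of any finite complex reflection group,
with arbitrary complex parameters, has a non-negative grading whose part
of degree zero is semisimple. If the Hecke relations have no multiple
roots, the algebra is isomorphic to the graded algebra of its radical
filtration. The grading comes from Frobenius weights. We use it to prove
the defect conjecture of Chlouveraki and Jacon and, when there are no
multiple roots, the Jantzen conjecture for Specht modules in all types.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $W\subset \mathrm{GL}(V)$ be a finite complex reflection group and $B$
its braid group. For a reflecting hyperplane $H$ let $e_H$ be the order of
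its pointwise stabilizer $W_H$, and let $T_H\in B$ be a braid reflection
around $H$. Choose numbers $q_{H,j}\in\C^\times$, for $0\le j<e_H$, that
depend only on $j$ and the $W$-orbit of $H$. The Hecke algebra $\cH_q$ is
the quotient of $\C B$ by the relations
\begin{equation}\label{eq:hecke}
  \prod_{j}(T_H-q_{H,j})=0 .
\end{equation}
Our main result puts a grading on all these algebras.

We call $q$ \emph{separated} if none of the polynomials \eqref{eq:hecke}
has a multiple root. For the Iwahori--Hecke relation $(T-q)(T+1)=0$ this
means $q\neq-1$. A grading of an algebra is \emph{positive} if it lives in
degrees $\ge0$ and the part of degree zero is semisimple. It is
\emph{tight} if, in addition, the algebra is generated in degrees $0$ and
$1$. A finite dimensional algebra has a tight grading if and only if it is
isomorphic to $\bigoplus_k J^k/J^{k+1}$, where $J$ is its radical.

\begin{theorem}[{cf.\ Theorems \ref{t:graded-deformation} and
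\ref{t:all-parameters}}]\label{t:intro-grading}
For every $W$ and every $q$, the algebra $\cH_q$ has a positive grading.
If $q$ is separated, it has a tight grading.
\end{theorem}

Gradings on Hecke algebras were discovered by Brundan--Kleshchev
\cite{BK} and Rouquier \cite{Rou} for the groups $G(r,1,n)$, and extended
to $G(r,p,n)$ by Rostam \cite{Ros}. For $G(r,1,n)$, positivity up to Morita
equivalence comes from the Koszulity of the cyclotomic category $\cO$
\cite{RSVV}. Losev \cite{Los} constructed graded lifts of the categories
$\cO$ of symplectic resolutions. These constructions need a presentation
or a geometric model that is special to the group. We know of no earlier
construction that covers the exceptional groups, or even the exceptional
Weyl groups.

The grading is compatible with deformation of the parameters, and this has
two applications. Fix integers $m_{H,j}$, put $\zeta_H=e^{2\pi i/e_H}$, and
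consider the cyclotomic parameters $\zeta_H^{\,j}y^{m_{H,j}}$. Let $q$ be
their value at a root of unity $y=y_0$. Substituting $y=y_0e^t$ gives a
Hecke algebra $\cH_R$ over $R=\C[[t]]$ with $\cH_R/t\cH_R=\cH_q$.

\begin{theorem}[{cf.\ Theorem \ref{t:defect}}]\label{t:intro-defect}
Assume that $\cH_R$ has a symmetrizing form, and let $b$ be a block. The
Schur elements of the irreducible characters in $b$ all vanish to the same
order $w$ at $t=0$. If $q$ is separated, every indecomposable projective
$b\cH_q$-module has Loewy length $2w+1$, and its radical and socle series
agree.
\end{theorem}

The first assertion is the defect conjecture of Chlouveraki and Jacon
\cite{CJ}. The symmetrizing form, predicted in general by \cite{BMM}, is
needed to define Schur elements and is thus part of the conjecture's
setting. Geck \cite{Geck} proved the assertion for Coxeter groups with
equal parameters. In \cite{CJ} it is proved for $G(r,p,n)$ and checked by
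computer in those exceptional cases where the blocks are known.

By Specht modules we mean the monodromy representations of the
Knizhnik--Zamolodchikov connections, as in \cite{GGOR}. Their Jantzen
filtrations are defined in subsection \ref{ss:stability}.

\begin{theorem}[{cf.\ Theorems \ref{t:semisimple} and
\ref{t:jantzen}}]\label{t:intro-jantzen}
Let $q$ be separated. The Jantzen filtration of every Specht module of
$\cH_q$ has semisimple layers. Moreover, the Specht module can be graded
so that the $k$-th step of this filtration is the part of degree $\ge k$.
\end{theorem}

This is the analog for Hecke algebras of the Jantzen conjecture for Verma
modules, proved by Beilinson and Bernstein \cite{BB}. For symmetric groups
the Jantzen filtration was determined by Shan \cite{Shan}, using affine Lie
algebras. Theorem \ref{t:intro-jantzen} includes the exceptional groups and
unequal parameters.

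\medskip

The idea behind Theorem \ref{t:intro-grading} is taken from Schn\"urer
\cite{Sch}. He puts weights on projective resolutions of perverse sheaves,
splits the weight filtration to get an extra grading on their endomorphism
algebra, and uses purity of extension groups to identify that algebra with
a graded one. See \cite{CH} for a general form of the last step. We apply
this to $\cH_q$, viewed as the endomorphism algebra of a projective
generator in the category of local systems that satisfy \eqref{eq:hecke}.
We use Frobenius weights where \cite{Sch} uses Hodge theory. The proofs
have three steps.

\textbf{Step 1} (see section \ref{s:weights}).
The braid group is the fundamental group of a variety over a number field.
If the parameters are roots of unity, a Frobenius element preserves the
relations \eqref{eq:hecke} and so acts on $\cH_q$. The simple modules are
pure local systems. Their extension groups have weights $\ge1$, and are
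pure of weight $1$ if $q$ is separated. The weight decomposition is the
grading we want. A density argument then gives arbitrary parameters.
Weight decompositions of completed fundamental groups are due to Pridham
\cite{Pri}. The compatibility of Galois symmetries with Hecke relations
goes back to Drinfeld \cite{Dri}, see also \cite{Mar}.

\textbf{Step 2} (see section \ref{s:defect}).
The algebra $\cH_R$ is the completion of a graded $\C[t]$-algebra with
$\deg t=2$. On each block a symmetrizing form can be chosen homogeneous,
and its degree is twice the defect.

\textbf{Step 3} (see section \ref{s:jantzen}).
We characterize Specht lattices and their duals by a stability condition.
Shift operators \cite{Opd} and the Mellin transform \cite{LS} turn the
family of Knizhnik--Zamolodchikov connections into one simple holonomic
$\cD$-module, whose nearby cycles are the quotient of these two lattices.
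As in \cite{BB}, the Jantzen layers are then pieces of a monodromy
filtration. They are semisimple by a theorem of Mochizuki, and tightness
forces each of them into a single degree.

\medskip

We do not treat Jantzen filtrations for non-separated parameters. Nor do
we prove that the category $\cO$ of a rational Cherednik algebra is Koszul:
its simple objects without full support are invisible on the Hecke side.

\section{Weights and Gradings}\label{s:weights}

\subsection{Braid Groups and Hecke Algebras}

We recall some facts from \cite{BMR}. Let $V^\reg$ be the complement of the
reflecting hyperplanes, $X=V^\reg/W$, and $x\in V^\reg$ a base point. The
group $B=\pi_1(X,x)$ contains $P=\pi_1(V^\reg,x)$ with index $|W|$. The
element $T_H$ is a positive meridian around the image of $H$ in $V/W$. It
is well defined up to conjugacy, and the conjugates of the $T_H$ generate
$B$. The power $T_H^{e_H}$ is a meridian of $H$ in $P$. The loop
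$\theta\mapsto e^{2\pi i\theta}x$ defines a central element
$\boldsymbol\pi$ of $B$.

The definition of $\cH_q$ makes sense for units $q_{H,j}$ of any
commutative ring $\Lambda$. We use throughout that $\cH_q$ is then a free
$\Lambda$-module of rank $|W|$. This freeness theorem was conjectured in
\cite{BMR} and is the work of many authors; see \cite{Eti} for
characteristic zero and \cite{Tsu} for the last cases in general.

\subsection{The Galois Action}

Let $K$ be a number field over which $V$, $W$ and $x$ are defined. The group
$\Gal(\ol K/K)$ acts on the profinite completion
$\hat B=\pi_1(X_{\ol K},x)$. Let $\chi$ be the cyclotomic character, with
values in $\hat\Z^\times$. The element $T_H$ generates an inertia group
along a geometrically irreducible divisor defined over $K$. Hence
$\sigma(T_H)$ is conjugate in $\hat B$ to $T_H^{\chi(\sigma)}$, for every
$\sigma\in\Gal(\ol K/K)$.

Let $\Lambda$ be a finite dimensional commutative $\Q_\ell$-algebra, and
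assume that the $q_{H,j}$ are units of a compact subring $\Lambda_0$. Then
$q^c$ is defined for $c\in\hat\Z$. The Hecke algebra over $\Lambda_0$ is
profinite, so $B\to\cH_q^\times$ extends to a continuous homomorphism
$\rho:\hat B\to\cH_q^\times$.

\begin{lemma}\label{l:galois}
For $\sigma\in\Gal(\ol K/K)$ there is an isomorphism of $\Lambda$-algebras
$\cH_{q^{\chi(\sigma)}}\to\cH_q$ that maps the class of $b\in B$ to
$\rho(\sigma(b))$.
\end{lemma}

\begin{proof}
For positive integers $c$, the polynomial $\prod_j(T^c-q_{H,j}^c)$ is
divisible by $\prod_j(T-q_{H,j})$. By continuity,
$\prod_j(\rho(T_H)^c-q_{H,j}^c)=0$ for all $c\in\hat\Z$. So
$\rho\circ\sigma$ satisfies the Hecke relations for $q^{\chi(\sigma)}$, and
the homomorphism exists. It is onto since $\sigma(B)$ is dense in $\hat B$.
Both algebras have the same dimension.
\end{proof}

\subsection{Frobenius}

Until the end of subsection \ref{ss:grading} we assume that all $q_{H,j}$
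are roots of unity, and we write $\cH=\cH_q$. We fix a prime $\ell$ and
identify $\ol\Q_\ell$ with $\C$. Let $z=(z_{H,j})$ be indeterminates, one
for each parameter. Let $\hat\cH$ be the Hecke algebra over $\C[[z]]$ with
parameters $q_{H,j}\exp(z_{H,j})$, and put $\cH_n=\hat\cH/(z)^n\hat\cH$.
Thus $\cH_1=\cH$. Each $\cH_n$ arises by extension of scalars from an
algebra of the kind considered in Lemma \ref{l:galois}.

Take $x$ general, and let $C$ be the intersection of $V^\reg$ with a general
affine line through $x$. Then $\pi_1(C,x)\to P$ is onto, by the
Zariski--Lefschetz theorem. The loops around the punctures of $C$ map to
conjugates of the $T_H^{e_H}$ and, at infinity, to $\boldsymbol\pi^{-1}$. We
choose $K$ so that it contains the $q_{H,j}$ and $C$ is defined over $K$.

The image of $\hat B$ in $\cH^\times$ is a compact $\ell$-adic Lie group, so
only finitely many primes divide its order. Choose a place of $K$ whose
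residue characteristic $p$ is neither one of these nor $\ell$. We also
require that $x$ and $C\to X$ have good reduction there, and that $X$ and
$C$ extend to complements of relative normal crossing divisors in smooth
proper schemes. This excludes finitely many places. Let $\F$ be the residue
field and $Q=|\F|$. By \cite[XIII]{SGA1}, specialization identifies the
prime-to-$p$ fundamental groups of $X_{\ol K}$ and $X_{\ol\F}$, and likewise
for $C$, compatibly with inertia and Frobenius. Thus every $\cH$-module
defines a lisse sheaf on $X_{\ol\F}$.

Let $\sigma\in\Gal(\ol K/K)$ lift the geometric Frobenius of $\F$. Raising
to the power $\chi(\sigma)$ sends $q_{H,j}\exp(z_{H,j})$ to
$q_{H,j}\exp(Q^{-1}z_{H,j})$. So Lemma \ref{l:galois} gives compatible
$\C$-algebra automorphisms $\varphi$ of the $\cH_n$ with
\[
  \varphi(\rho(b))=\rho(\sigma(b)),\qquad \varphi(z_{H,j})=Q^{-1}z_{H,j}.
\]
We replace $\sigma$ by a power, and $\F$ by the corresponding extension, so
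that $\varphi$ fixes the isomorphism class of each simple $\cH$-module. An
eigenvalue of absolute value $Q^{i/2}$ is said to have \emph{weight} $i$.

\subsection{Purity}

We need the following results on a smooth geometrically connected variety
$Y$ over $\F$.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} A geometrically irreducible lisse Weil sheaf on $Y$ becomes
pure of weight $0$ after multiplying its Frobenius by a suitable scalar
(\cite[1.3.4, 1.3.14]{WeilII}, \cite[VII.7]{Laf}, \cite[1.6]{Del12}).
\item\label{W2} If $\cV$ is lisse and pure of weight $0$, the weights of
$H^1(Y_{\ol\F},\cV)$ are integers $\ge1$ (\cite[3.3.5]{WeilII}).
\item\label{W3} If moreover $Y$ is a curve, the subspace of classes that
vanish on all inertia groups at infinity is pure of weight $1$
(\cite[3.2.3]{WeilII}).
\end{enumerate}

\begin{proposition}\label{p:purity}
Let $J$ be the radical of $\cH$.
\begin{enumerate}
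\item On $\cH/J$ the automorphism $\varphi$ is pure of weight $0$.
\item Its weights on $J/J^2$ are integers $\le-1$.
\item If $q$ is separated, $J/J^2$ is pure of weight $-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each simple module $D$ choose $\varphi_D\in\mathrm{GL}(D)$ with
$\varphi_D(hd)=\varphi(h)\varphi_D(d)$. This makes $D$ a geometrically
irreducible Weil sheaf on $X_\F$, with Frobenius $\varphi_D$ at $x$. By
\ref{W1} we may assume that it is pure of weight $0$. On the factor
$\End(D)$ of $\cH/J$, the map $\varphi$ is conjugation by $\varphi_D$. This
proves (a).

For simple modules $D$, $D'$ put $\cV=\Hom(D,D')$. This is a simple
$\cH$-bimodule and a lisse sheaf of weight $0$. The space of bimodule maps
$J/J^2\to\cV$ is $\Ext^1_\cH(D,D')$. Hence there is a $\varphi$-equivariant
isomorphism
\[
  J/J^2\cong\bigoplus_{D,D'}\Hom(D,D')\otimes\Ext^1_\cH(D,D')^*.
\]
The $\cH$-modules form a full subcategory of the lisse sheaves on
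$X_{\ol\F}$. So $\Ext^1_\cH(D,D')$ embeds, compatibly with Frobenius, in
$H^1(X_{\ol\F},\cV)$. Now (b) follows from \ref{W2}.

Let $q$ be separated. The image of $\pi_1(C)$ has finite index in $B$, so
$H^1(X_{\ol\F},\cV)$ embeds in $H^1(C_{\ol\F},\cV)$. By \ref{W3} it remains
to show that an extension $0\to D'\to M\to D\to0$ of $\cH$-modules splits
over each inertia group of $C$. It suffices that $T_H$ and
$\boldsymbol\pi$ act semisimply on $M$. For $T_H$ this follows from
\eqref{eq:hecke}.

Since $\boldsymbol\pi$ is central, its nilpotent part is a nilpotent
endomorphism of the module $M$. It can be non-zero only if $D\cong D'$ and
the extension does not split. In that case $M$ is a free module over
$\End_\cH(M)=\C[\epsilon]/(\epsilon^2)$, and $\boldsymbol\pi$ acts by some
$\omega(1+c\epsilon)$ with $\omega\in\C^\times$. The eigenspaces of $T_H$
are free over this ring, so the determinant of $T_H$ over it lies in $\C$.
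The conjugates of the $T_H$ generate $B$, so
$\det\boldsymbol\pi=\omega^{\dim D}(1+c\epsilon\dim D)$ lies in $\C$ as
well. Thus $c=0$.
\end{proof}

\subsection{The Grading}\label{ss:grading}

\begin{theorem}\label{t:graded-deformation}
Assume that the $q_{H,j}$ are roots of unity. There is a positively graded
$\C[z]$-algebra $\mathbf A=\bigoplus_{i\ge0}\mathbf A^i$, with
$\deg z_{H,j}=2$ and free of rank $|W|$, such that
\[
  \mathbf A\otimes_{\C[z]}\C[[z]]\cong\hat\cH .
\]
If $q$ is separated, $\mathbf A$ is generated over $\C[z]$ by $\mathbf A^0$
and $\mathbf A^1$. In particular, $\cH_q=\mathbf A/(z)$ has a positive
grading, which is tight if $q$ is separated.
\end{theorem}

\begin{proof}
For a finite dimensional space with an action of $\varphi$, call the sum of
the generalized eigenspaces of weight $-i$ its part of degree $i$. Degrees
add under multiplication in $\cH_n$.

The space $J^k/J^{k+1}$ is a quotient of $(J/J^2)^{\otimes k}$. By
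Proposition \ref{p:purity}, all degrees in $\cH$ are therefore non-negative
integers, and the part of degree zero maps isomorphically onto $\cH/J$. If
$q$ is separated, $J^k/J^{k+1}$ lies in degree $k$, so $\cH$ is generated in
degrees $0$ and $1$.

The kernel of $\cH_{n+1}\to\cH_n$ is $\cH\otimes(z)^n/(z)^{n+1}$, which
lives in degrees $\ge2n$. So the part of degree $i$ in $\cH_n$ is
independent of $n>i/2$. It defines a subspace $\mathbf A^i$ of
$\hat\cH=\varprojlim\cH_n$. Lift a homogeneous basis of $\cH$ to homogeneous
elements of $\mathbf A=\bigoplus\mathbf A^i$. They form a basis of $\hat\cH$
over $\C[[z]]$, and hence a basis of $\mathbf A$ over $\C[z]$. The statement
on generators follows from the graded Nakayama lemma.
\end{proof}

\subsection{Arbitrary Parameters}

\begin{theorem}\label{t:all-parameters}
For any complex parameters $q$, the algebra $\cH_q$ has a positive grading.
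If $q$ is separated, it has a tight grading.
\end{theorem}

\begin{proof}
Let $\mathbb T$ be the torus of all parameters. Let $Z\subset\mathbb T$ be
either the set of $q$ for which $\cH_q$ has no positive grading, or the set
of separated $q$ for which it has no tight grading.

We claim that $Z$ is constructible and defined over $\Q$. The degrees of a
tight grading are at most $|W|$. Given a positive grading, fix a
homogeneous basis. Whether another assignment of degrees to this basis,
with the same elements of degree zero, is a grading depends only on which
structure constants vanish. There are finitely many such patterns. So if a
positive grading exists, there is one whose degrees are bounded in terms of
$|W|$. The existence of a basis defining a positive (or tight) grading with
bounded degrees is a constructible condition on $q$, by Chevalley's theorem.
This proves the claim.

Suppose that $q\in Z$. By \cite{Cas} there are a prime $\ell$ and an
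identification $\C\cong\ol\Q_\ell$ under which all $q_{H,j}$ are
$\ell$-adic units. The image of $\chi$ is open in $\hat\Z^\times$. Hence, if
$n$ is sufficiently divisible and $a\in\Z$, it contains the element $c$ with
$\ell$-component $1+an$ and all other components $1$, and we have
$q^c=q^{1+an}$. By Lemma \ref{l:galois}, $Z$ contains $q^{1+an}$ for all
$a\in\Z$. Here we use that $q^c$ is separated if $q$ is, since $c$ is a
unit.

The Zariski closure of these points is a coset $q\mathbb S$ of a closed
subgroup $\mathbb S$ containing $q^n$. Points of finite order are dense in
such a coset. Being constructible, $Z$ contains a dense open subset of
$q\mathbb S$, and hence a point of finite order. This contradicts Theorem
\ref{t:graded-deformation}.
\end{proof}

\section{Defects of Blocks}\label{s:defect}

\subsection{Cyclotomic Hecke Algebras}

From now on $q$ and $\cH_R$ are as in the introduction. Substituting
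$z_{H,j}=m_{H,j}t$ in $\mathbf A$ gives a positively graded $\C[t]$-algebra
$A$, with $\deg t=2$ and $A\otimes_{\C[t]}R=\cH_R$. The cyclotomic algebra
specializes to $\C W$ at $y=1$. So its discriminant is a non-zero Laurent
polynomial in $y$, and $\cH_R[t^{-1}]$ is semisimple.

Let $v$ be a square root of $t$, of degree $1$, and put
$A_{\mathrm{ss}}=A/(t-1)$. Sending $a\in A^i$ to $\ol a\otimes v^i$ defines
an isomorphism of graded algebras
\begin{equation}\label{eq:generic}
  A\otimes_{\C[t]}\C[v^{\pm1}]\cong A_{\mathrm{ss}}\otimes_\C\C[v^{\pm1}].
\end{equation}
Thus $A_{\mathrm{ss}}$ is semisimple. The simple modules of
$\cH_R\otimes_R\C((v))$ are the $U((v))$, where $U$ runs through the simple
$A_{\mathrm{ss}}$-modules.

The blocks of $\cH_q$ lift to blocks of $\cH_R$. The center of $\cH_R$ is
the completion of the center $Z(A)$ of $A$, and $Z(A)^0\subset Z(A^0)$ is a
product of copies of $\C$. So the block idempotents $b$ lie in $A^0$, and
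$Z(bA)^0=\C$.

\subsection{Schur Elements and Loewy Series}

If $\tau$ is a symmetrizing form on $\cH_R$, the Schur elements $c_\psi$ of
the irreducible characters $\psi$ of $\cH_R\otimes_R\C((v))$ are defined by
$\tau=\sum_\psi\psi/c_\psi$.

\begin{theorem}\label{t:defect}
Let $\tau$ be a symmetrizing form on $\cH_R$ and $b$ a block. There is a
number $w$ such that:
\begin{enumerate}
\item for every $\psi$ in $b$, the order of $c_\psi$ with respect to $t$ is
$w$;
\item $b\cH_q$ has a symmetrizing form that is supported in degree $2w$;
\item if $q$ is separated, each indecomposable projective $b\cH_q$-module
has Loewy length $2w+1$, and its radical and socle series agree.
\end{enumerate}
\end{theorem}

\begin{proof}
The $\C[t]$-linear trace forms $bA\to\C[t]$ form a finitely generated
graded $Z(bA)$-module. Its completion is free of rank one over the local
ring $Z(b\cH_R)$, with generator $\tau$. By Nakayama's lemma it also has a
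homogeneous generator $\tau'$, which is again a symmetrizing form. Define
$w$ by requiring that $\tau'$ lowers degrees by $2w$. Reduction of $\tau'$
modulo $t$ gives (b).

Under \eqref{eq:generic} we have $\tau'=v^{-2w}(\tau_1\otimes1)$ for a
symmetrizing form $\tau_1$ on $bA_{\mathrm{ss}}$. Hence every Schur element
for $\tau'$ is a non-zero complex multiple of $v^{2w}$. The forms $\tau$ and
$\tau'$ differ by a unit of $Z(b\cH_R)$. This unit acts on each simple
module by a unit of $\C[[v]]$. This proves (a).

Put $E=b\cH_q$, and let $q$ be separated. By tightness the $k$-th power of
the radical of $E$ is $E^{\ge k}$. The $k$-th socle is its orthogonal for
the form in (b), which is $E^{\ge2w+1-k}$. If $e\in E^0$ is a primitive
idempotent, then $E^{2w}e$ is dual to $eE^0\ne0$. So both series of $Ee$
are the filtration by degree, and they have length $2w+1$.
\end{proof}

\section{Jantzen Filtrations}\label{s:jantzen}

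In this section $q$ is separated.

\subsection{Specht Lattices}\label{ss:specht}

Let $\alpha_H$ be a linear form with kernel $H$, and put
\[
  \varepsilon_{H,j}=\frac1{e_H}\sum_{g\in W_H}\det(g)^jg,\qquad
  a_H=\sum_je_Hm_{H,j}\,\varepsilon_{H,j}.
\]
For $\lambda\in\Irr W$ and $s\in\C$, the Knizhnik--Zamolodchikov connection
\[
  \nabla_s=d-s\sum_Ha_H\,d\log\alpha_H
\]
on the trivial bundle $V^\reg\times\lambda$ is flat and $W$-equivariant. It
descends to a connection on $X$ with regular singularities. Its monodromy
representation $M_\lambda(s)$ depends holomorphically on $s$ and satisfies
the cyclotomic Hecke relations with $y=e^{2\pi is}$ \cite[\S4]{BMR}.

At $s=0$ we obtain the simple $W$-modules. So for \emph{general} $s$,
meaning outside a countable set, the $M_\lambda(s)$ are the distinct simple
modules of the semisimple Hecke algebra at $y=e^{2\pi is}$.

If $e^{2\pi is_0}=y_0$, expansion in $t=2\pi i(s-s_0)$ gives an
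$\cH_R$-module $S_\lambda(s_0)$ that is free over $R$. For fixed $s_0$, the
$S_\lambda(s_0)[t^{-1}]$ are the distinct simple $\cH_R[t^{-1}]$-modules,
and they are absolutely simple. For $s_0>0$ we call $S_\lambda(s_0)$ a
\emph{Specht lattice}, and its reduction $M_\lambda(s_0)$ a \emph{Specht
module}.

\subsection{Stability}\label{ss:stability}

For a non-zero $\cH_q$-module $M$ put
\[
  \theta(M)=\sum_{H,j}e_Hm_{H,j}\dim\ker\big(T_H-q_{H,j}\mid M\big),\qquad
  \mu(M)=\frac{\theta(M)}{\dim M}.
\]
The $T_H$ act semisimply, so $\theta$ is additive in exact sequences. We
call $M$ \emph{stable} if $\mu(M')<\mu(M)$ for all non-zero proper
submodules $M'$, and \emph{costable} if $\mu(M')>\mu(M)$ for all of them. A
lattice is (co)stable if its reduction is.

\begin{lemma}\label{l:unique}
A simple module over $\cH_R[t^{-1}]$ contains at most one stable and at most
one costable lattice, up to homothety. The same holds after extending
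scalars from $R$ to $\C[[v]]$.
\end{lemma}

\begin{proof}
Scale two stable lattices so that one is contained in the other and the
induced map on reductions is non-zero. The reductions have the same
composition factors, hence the same value of $\mu$. A non-zero map between
stable modules with the same $\mu$ is an isomorphism. By Nakayama's lemma
the lattices are equal. The costable case is the same.
\end{proof}

\begin{proposition}\label{p:stable}
The lattice $S_\lambda(s_0)$ is stable for $s_0>0$ and costable for
$s_0<0$.
\end{proposition}

\begin{proof}
Let $M'$ be a non-zero proper submodule of $M=M_\lambda(s_0)$. Since the
connection is regular, $M'$ corresponds to a $W$-equivariant algebraic
subbundle $\cF$ of $V^\reg\times\lambda$ preserved by $\nabla_{s_0}$. It
extends to a subbundle outside a subset of codimension two in $V$.

The fiber $\cF_H$ at a general point of $H$ is a $W_H$-stable subspace of
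$\lambda$. The eigenvalues of $T_H$ on $M'$ are determined by the action of
$W_H$ and the residue on this fiber: the summand $\varepsilon_{H,j}\cF_H$
contributes the eigenvalue $\zeta_H^{\,j}e^{2\pi is_0m_{H,j}}=q_{H,j}$. As
$q$ is separated, we get $\sum_H\tr(a_H\mid\cF_H)=\theta(M')$. The same
formula for $M$ shows that the central element $\sum_Ha_H$ acts on
$\lambda$ by the scalar $\mu(M)$.

Restrict $\cF$ to a general line, and extend it to a subbundle of the
trivial bundle on the projective completion. The residues of $\nabla_{s_0}$
are $-s_0a_H$ at the finite punctures and $s_0\mu(M)$ at infinity. The
residue formula gives
\[
  \deg\cF=s_0\big(\theta(M')-\mu(M)\dim M'\big).
\]
A subbundle of a trivial bundle has degree $\le0$, with equality only if it
is constant. If the degree were zero, $\cF$ would be constant on every
general line, hence on $V^\reg$. It would then define a non-zero proper
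$W$-submodule of $\lambda$. So $\deg\cF<0$, which proves both assertions.
\end{proof}

Let $S$ be a Specht lattice and $\ol S=S/tS$. By subsection \ref{ss:specht}
and the two results above, $S[t^{-1}]$ contains a unique costable lattice
$S^*$ with $S\subset S^*$ and $S\not\subset tS^*$. The \emph{Jantzen
filtration} of $\ol S$ is
\[
  \ol S^{(k)}=\text{the image of }S\cap t^kS^*\text{ in }\ol S,\qquad k\ge0 .
\]

\begin{remark}
This agrees with the definition by a contravariant form. Suppose that
$\cH_R$ has an $R$-linear anti-involution that sends each $T_H$ to a
conjugate of itself, and that $S$ carries a non-zero contravariant form. For
Coxeter groups one takes $T_w\mapsto T_{w^{-1}}$. Duality preserves
$\theta$ and exchanges submodules with quotients. So the dual lattice of $S$
is costable, and hence homothetic to $S^*$.
\end{remark}

\subsection{Shift Operators and the Mellin Transform}

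Fix $\lambda$. Let $\cD(X)$ be the ring of differential operators on the
affine variety $X$. The connections $\nabla_s$ make
\[
  N=\big(\cO(V^\reg)\otimes\lambda\big)^W[s]
\]
a $\cD(X)[s]$-module, finitely generated and projective over $\cO(X)[s]$.
The module $N\otimes_{\C[s]}\C(s)$ is simple over $\cD(X)\otimes\C(s)$.
Indeed, a non-zero proper submodule would specialize to one for all but
finitely many values of $s$.

\begin{lemma}\label{l:shift}
There are an integer $\nu\ge1$ and an injective $\cD(X)$-linear map
$u:N\to N$ such that $us=(s+\nu)u$, and such that $N/uN$ is killed by a
non-zero polynomial in $s$.
\end{lemma}

\begin{proof}
The Hecke algebras at $s$ and $s+1$ are equal. So for general $s$ there is a
permutation $\gamma$ of $\Irr W$ with
$M_{\lambda'}(s+1)\cong M_{\gamma\lambda'}(s)$ for all $\lambda'$. Some
$\gamma$ occurs for uncountably many $s$. Characters are entire functions
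of $s$, so this $\gamma$ works for all general $s$. Let $\nu$ be its order.

For general $s$, the regular connections $\nabla_{s+\nu}$ and $\nabla_s$
have isomorphic monodromy. Hence the equation
\begin{equation}\label{eq:shift}
  \nabla_s\circ\Phi=\Phi\circ\nabla_{s+\nu}
\end{equation}
has a non-zero solution $\Phi$ in $(\cO(V^\reg)\otimes\End\lambda)^W$. This
space has countable dimension, so one finite dimensional subspace contains
non-zero solutions for uncountably many $s$. On this subspace
\eqref{eq:shift} is a linear system with coefficients in $\C[s]$. It
therefore has a non-zero solution $\Phi(s)$ that is polynomial in $s$.

Put $(un)(s)=\Phi(s)\,n(s+\nu)$. Then $u$ is $\cD(X)$-linear and
$us=(s+\nu)u$. By simplicity, $u$ becomes bijective over $\C(s)$. This
gives the remaining assertions.
\end{proof}

Let $\cM=\bigcup_{r\ge0}u^{-r}N\subset N\otimes_{\C[s]}\C(s)$. If we let
$u\partial_u$ act as $-s/\nu$, then $\cM$ is a $\cD$-module on
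$X\times\mathbb G_m$, where $u$ is the coordinate of $\mathbb G_m$.

\begin{proposition}\label{p:simple}
The $\cD$-module $\cM$ is simple and holonomic.
\end{proposition}

\begin{proof}
A non-zero submodule $\cM'$ meets $N$ non-trivially. Since
$N\otimes\C(s)$ is simple, $\cM'$ contains $f(s)N$ for some polynomial
$f\ne0$. For $r\ge0$ it then contains both $f(s)u^rN$ and
$u^rf(s)N=f(s+r\nu)u^rN$. The two polynomials are coprime for large $r$. So
$\cM'$ contains $u^rN$ and equals $\cM$.

Fix generators of the algebra $\cO(X)[s]$ and of the module $N$ over it.
Let $N_r$ be spanned by the products of a module generator with a monomial
of degree $\le r$. Then $\dim N_r=O(r^{\dim X+1})$. There is a constant $c$
such that $u$, $s$ and a fixed finite set of generators of $\cD(X)$ all map
$N_r$ into $N_{r+c}$. These elements and $u^{-1}$ therefore map
$u^{-r}N_{2cr}$ into $u^{-r-1}N_{2c(r+1)}$. Hence $\cM$ has
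Gelfand--Kirillov dimension at most $\dim X+1$, so it is holonomic.
\end{proof}

\subsection{Semisimplicity of the Layers}

We use the following theorem of Mochizuki \cite[\S19.4]{Moc}, conjectured by
Kashiwara. Let $\cM$ be a semisimple algebraic holonomic $\cD$-module on
$X\times\mathbb G_m$, not necessarily regular. Let $\Psi_\alpha\cM$ be its
nearby cycles along $u=0$ with exponent $\alpha$, that is, the
corresponding graded piece of the Kashiwara--Malgrange filtration. Then the
graded pieces of the monodromy filtration of the nilpotent operator
$u\partial_u-\alpha$ on $\Psi_\alpha\cM$ are semisimple $\cD_X$-modules.

\begin{theorem}\label{t:semisimple}
For every Specht lattice $S$ and every $k\ge0$, the $\cH_q$-module
$\ol S^{(k)}/\ol S^{(k+1)}$ is semisimple.
\end{theorem}

\begin{proof}
Write $S=S_\lambda(s_0)$ with $s_0>0$, and let $\alpha=-s_0/\nu$. In Lemma
\ref{l:shift} we may multiply $\Phi$ by $s-s_0$, and so assume that
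$uN\subset(s-s_0)N$.

The submodules $u^rN$, for $r\in\Z$, are finitely generated over
$\cD(X)[s]$, and $N/uN$ is killed by a non-zero polynomial in $u\partial_u$.
So they form a good $V$-filtration of $\cM$ along $u=0$. Any two good
$V$-filtrations are commensurable. Hence, for large $r$, the module
$\Psi_\alpha\cM$ is the generalized eigenspace of $s$ for the eigenvalue
$s_0$ on $u^{-r}N/u^rN$. The operator $u\partial_u-\alpha$ acts on it as a
non-zero multiple of $t$.

The map $u^{\pm r}$ identifies the completion of $N$ at $s_0\pm r\nu$ with
the completion of $u^{\pm r}N$ at $s_0$. Taking monodromy, we obtain two
lattices in $S[t^{-1}]$,
\[
  S_\lambda(s_0+r\nu)\subset S_\lambda(s_0-r\nu).
\]
For large $r$ the first is stable and the second costable, by Proposition
\ref{p:stable}. By Lemma \ref{l:unique}, $\Psi_\alpha\cM$ is therefore a
connection on $X$ with monodromy representation
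\[
  \Psi=S^*/t^aS
\]
for some integer $a$. Our normalization of $\Phi$ gives $a\ge1$.

On $\Psi$ we have $\ker t=t^{a-1}S/t^aS\cong\ol S$. This isomorphism
identifies $\ker t\cap\im t^{k+a-1}$ with $\ol S^{(k)}$. For any nilpotent
operator $t$ and any $j\geq 0$, the quotient
\[
  (\ker t\cap\im t^j)/(\ker t\cap\im t^{j+1})
\]
is a direct summand of a graded piece of the monodromy filtration
\cite[1.6]{WeilII}. Proposition \ref{p:simple} and Mochizuki's theorem show
that it is semisimple.
\end{proof}

\subsection{Comparison with the Grading}

\begin{theorem}\label{t:jantzen}
Give $\cH_q$ the tight grading of Theorem \ref{t:graded-deformation}. Every
Specht module $\ol S$ has a compatible grading with
$\ol S^{(k)}=\ol S^{\ge k}$ for all $k\ge0$. In particular, if $\ol S$ has
a simple head, its Jantzen filtration is its radical series.
\end{theorem}

\begin{proof}
Extend scalars from $R$ to $\C[[v]]$, keeping the names $S$ and $S^*$. By
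\eqref{eq:generic} these are lattices in $U((v))$, for a simple
$A_{\mathrm{ss}}$-module $U$.

We first show that they are graded. Let $g\in\C^\times$ act on $A^i$ by
$g^i$ and on $U((v))$ by $v\mapsto gv$. Then $gS$ is a lattice whose
reduction is $\ol S$ twisted by $g$. As $g$ is trivial on $A^0$, this twist
fixes all simple modules and preserves $\theta$. So $gS$ is stable, and
$gS=v^cS$ for some $c$ by Lemma \ref{l:unique}. Comparing top exterior
powers gives $c=0$. Hence $S$ is graded, and so is $S^*$ by the same
argument. In particular, $\ol S$ and its Jantzen filtration are graded.

Now consider the graded lattice
\[
  L=\sum_{k\ge0}v^{-k}\,(S\cap v^{2k}S^*).
\]
Choose a basis $(x_i)$ of $S$ such that $(v^{-2k_i}x_i)$ is a basis of
$S^*$. Then $(v^{-k_i}x_i)$ is a basis of $L$. One sees in this basis that
multiplication by $v^{-k}$ on $S\cap v^{2k}S^*$ induces an isomorphism of
$\cH_q$-modules
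\begin{equation}\label{eq:middle}
  \bigoplus_{k\ge0}\ol S^{(k)}/\ol S^{(k+1)}\cong L/vL .
\end{equation}
It lowers degrees by $k$ on the $k$-th summand.

By Theorem \ref{t:semisimple}, $L/vL$ is semisimple, so $A^1L\subset vL$.
Thus $L$ is preserved by $A^0$ and $v^{-1}A^1$. By tightness, these generate
the subalgebra $A_{\mathrm{ss}}\otimes1$ in \eqref{eq:generic}. Since $U$ is
simple, $L=v^cU[[v]]$ for some $c$. So $L/vL$ is concentrated in degree $c$,
and by \eqref{eq:middle} the $k$-th Jantzen layer is concentrated in degree
$c+k$. Shifting the grading by $c$ proves the first assertion.

If $\ol S$ has a simple head, it is generated by its part of degree zero.
By tightness, the $k$-th term of its radical series is then $\ol S^{\ge k}$.
\end{proof}

\end{document}
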